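# The spin Drude weight of the easy-plane XXZ chain at all temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the zero-field spin Drude weight of the XXZ spin-1/2 chain at every finite temperature and every commensurate anisotropy $\Delta=\cos(\pi l/m)$. The charges of Prosen and Ilievski are shown to be quasilocal in every Gibbs state and, together with the magnetization, to saturate the Mazur bound. The result is an integral of the form proposed by Zotos, whose only input is the ratio of two impurity partition functions. It holds for both orders of the long-time and thermodynamic limits. As an application, we prove that spin transport is ballistic for all $-1<\Delta<1$ at all finite temperatures, and that the Drude weight is discontinuous at every commensurate anisotropy. No string hypothesis or completeness assumption is used.

## 1. Introduction

The XXZ chain is the basic model in which to ask whether integrability makes transport ballistic at positive temperature. For the spin current in zero field this question has been unusually resistant. The current is odd under spin flip, whereas the local charges generated by the fundamental transfer matrix are even. Zotos [1] derived a nonzero Drude weight from the thermodynamic Bethe ansatz (TBA), but Benz et al. [2] questioned the method and obtained a different answer from another basis of excitations. Prosen and Ilievski [3,4] then found quasilocal charges with an odd component, which Prosen [5] and Pereira et al. [6] made exactly conserved on a ring. They give a lower bound at leading order in the inverse temperature $\beta$. Later work [7–10] supported Zotos' formula and predicted a discontinuous dependence on $\Delta$ at every temperature. These derivations rely on the TBA formalism or assume that the known charges are complete; see [11] for a review.

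Two problems are singled out at the end of [5]: to treat finite temperatures, and to decide whether the Mazur bound is saturated. The first is obstructed by the fact that the charges are quasilocal in the Hilbert–Schmidt norm but not in the operator norm. We know of no published proof that the Drude weight is even positive at a finite temperature when $0<|\Delta|<1$.

Here we solve both problems for commensurate anisotropies. For $\Delta=\cos\eta$ with $\eta=\pi l/m$, the Drude weight is $\beta D$, where

$$D=\frac{m^2\sin\eta}{16\pi\beta^2}\int_{\mathbb R}\frac{(\partial_\lambda\vartheta)^2}{\partial_\beta\vartheta}\,d\lambda,\qquad \vartheta=\frac{g_2}{g_1+g_2}.\tag{1}$$

The numbers $g_1,g_2$ are relative partition functions of the open chain with an explicit impurity of rapidity $\lambda$ at its end. For incommensurate anisotropies we obtain a strictly positive lower bound, and prove that it is the exact value on a dense $G_\delta$ set. Whether it is exact at every incommensurate point remains open.

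The proof regards the auxiliary space of the Lax operator as an $m$-level impurity that can be moved unitarily along the chain. It generates a charge and a current that are harmonic functions on a strip. At the edge of the strip the impurity splits into two spin-flip symmetric parts, and the odd components of current and charge become proportional. A contour integral then determines the conserved part of the spin current.

Several ingredients have a history. Unitary nilpotent representations appear in [12], their two-variable structure in [13], integrable impurities in [14], and an algebraic construction of currents in [15]. The role of the edge is suggested by the identification of the odd charges with the last two Bethe strings [7,8]. Our thermal estimates adapt Araki's transfer operator [16], using arguments of Lasota–Yorke and Doeblin type.

In Section 2 we construct the impurity, and in Section 3 we prove that it mixes in every Gibbs state. Section 4 establishes quasilocality at finite temperature. Section 5 analyses the edge of the strip, and Section 6 proves saturation and (1). Section 7 treats periodic boundary conditions. Section 8 applies the result to the whole easy-plane regime.

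### 1.1. The XXZ model

The Hamiltonian is $H=\sum_x h_x$, with $0<\eta<\pi$ and

$$h_x=2\sigma^+_x\sigma^-_{x+1}+2\sigma^-_x\sigma^+_{x+1}+\cos\eta\,\sigma^z_x\sigma^z_{x+1},\qquad j_x=i(\sigma^+_x\sigma^-_{x+1}-\sigma^-_x\sigma^+_{x+1}).$$

Thus $\dot\sigma^z_x=4(j_{x-1}-j_x)$. Let $\tau$ be the shift $x\to x+1$, $P$ the spin flip, and $\omega$ the Gibbs state at $0<\beta<\infty$. Put

$$\operatorname{cov}(a,b)=\tfrac12\omega(a^\dagger b+ba^\dagger)-\omega(a^\dagger)\omega(b),\qquad \langle a,b\rangle=\sum_x\operatorname{cov}(a,\tau^xb).$$

Completing the local operators modulo null vectors gives the Hilbert space $\mathcal H$ of extensive observables [17], on which time evolution is unitary. Translates define the same vector, so we often omit site labels. A vector is *real* if it is a limit of Hermitian operators, and *odd* if $P$ reverses its sign. The averages $j_T=T^{-1}\int_0^Tj(t)\,dt$ converge to the projection $\bar j$ of $j$ on the conserved vectors. In the normalization of [5],

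$$D=\tfrac12\langle\bar j,\bar j\rangle=\tfrac12\inf_T\langle j_T,j_T\rangle.\tag{2}$$

We use the Lieb–Robinson bound and two standard facts about spin chains [16,18,19].

**(G1)** Let $H'$ be a sum of some of the $h_x$. Let $V$ act on a bounded number of sites and on a finite-dimensional auxiliary space. For bounded complex $s$, the operators $e^{sH'}Ve^{-sH'}$ and $(e^{sH'}e^{-s(H'+V)})^{\pm1}$ are bounded. They lie within $C4^{-r}$ of operators supported within distance $r$ of $V$. These estimates are uniform in $H'$ and $\eta$. The operators converge in infinite volume and depend analytically on $s$ and $V$.

**(G2)** Finite-volume Gibbs states converge, on the line and on a half-line, to faithful KMS states. On the line the KMS state is unique, also after a local perturbation, and $\omega$ clusters exponentially.

By (G1), changing a few bonds changes a Gibbs state on positive operators by at most a bounded factor. Also, the partition function of $n$ sites is comparable to $\Lambda^n$ for some $\Lambda>0$. Throughout, $c,C>0$ and $\rho<1$ denote constants that may change from line to line.

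## 2. Unitary Lax operator and a movable impurity

Until Section 8, let $\eta=\pi l/m$ with coprime $0<l<m$. Write

$$z=u+i\lambda,\qquad u_0=\frac{\pi}{2m},\qquad S=\{|u|<u_0\}.$$

Let $\bar S=[-u_0,u_0]\times[-\infty,\infty]$ be the compactified strip. The auxiliary space has basis $|k\rangle$, $0\le k<m$, and $K|k\rangle=k|k\rangle$. Set $w_0=w_m=0$ and

$$w_k=\sin k\eta\,\sqrt{\frac{\sin(k\eta+2u)}{\sin k\eta}},\qquad 0<k<m.$$

These numbers are real for $|u|\le u_0$. On each pair $(|{\uparrow},k\rangle,|{\downarrow},k-1\rangle)$, $0\le k\le m$, with nonexistent vectors omitted, define

$$L=\frac1{|\cos z|}\begin{pmatrix}\cos(\bar z+k\eta)&-w_k\\ w_k&\cos(z+k\eta)\end{pmatrix}.\tag{3}$$

Since $|\cos(z+k\eta)|^2+w_k^2=|\cos z|^2$, the operator $L$ is unitary. It is continuous on $\bar S$ and commutes with $\sigma^z-2K$. Its logarithmic derivative is the Hermitian operator

$$p=-iL^\dagger\partial_\lambda L=\frac1{|\cos z|^2}\begin{pmatrix}\frac12\sin(2u+2k\eta)&-w_k\sin(z+k\eta)\\-w_k\sin(\bar z+k\eta)&-\frac12\sin(2u+2k\eta)\end{pmatrix}.\tag{4}$$

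For $z\in S$, let $W$ be diagonal with $W_0=1$ and $W_k/W_{k-1}=\sin k\eta/w_k$. Then $L=WL^\flat W^{-1}/|\cos z|$, where

$$L^\flat=\begin{pmatrix}\cos(\bar z+k\eta)&-\sin(z+\bar z+k\eta)\\ \sin k\eta&\cos(z+k\eta)\end{pmatrix}.$$

This is the Lax operator of [5] with spectral parameter $(\pi+\eta)/2+i\lambda$ and spin $-\frac12-u/\eta$. With $L'=-i\partial_\lambda L$, the Sutherland identity [5] reads

$$[h_0,L_0L_1]=2\sin\eta\,(L_0L_1'-L_0'L_1).$$

Equivalently,

$$\tilde h:=L_0^\dagger h_0L_0+2\sin\eta\,p_0=L_1(h_0+2\sin\eta\,p_1)L_1^\dagger.\tag{5}$$

The impurity Hamiltonian is $\tilde H=H-h_0+\tilde h$. By (5), conjugation with $L_1$ moves the impurity by one bond. Hence the automorphism

$$\theta(O)=\tau^{-1}(L_1^\dagger OL_1)$$

commutes with the dynamics of $\tilde H$ and preserves its Gibbs state $\omega_z$. Let $\mathcal A_-$ and $\mathcal A_+$ be generated by the auxiliary matrices and the spins at $x\le0$ and $x\ge1$, respectively. Then $\theta\mathcal A_-\subset\mathcal A_-$, and $\theta=\tau^{-1}$ on the left spins. Likewise $\theta^{-1}\mathcal A_+\subset\mathcal A_+$. An operator supported in $[-n,n]$ is moved into $\mathcal A_-$ by $\theta^{n}$ and into $\mathcal A_+$ by $\theta^{-n-1}$.

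Differentiating $\theta\tilde H=\tilde H$ in $\lambda$ gives a continuity equation for $p=p_0$:

$$\dot p=(\theta-1)f,\qquad f=-\partial_\lambda\tilde h.\tag{6}$$

For $z\in S$, introduce

$$A=W\sum_{k=1}^{m-1}|k\rangle\langle k-1|\,W^{-1},\qquad G=\tfrac12\partial_u\log W,\qquad \zeta=\tfrac12\tan z\,\sigma_0^z-\frac{\sigma_0^+A}{\cos z}.$$

**Lemma 1.** *We have $L^\dagger A^aL=\sum_bM_{ab}A^b$, where the nonzero entries of $M$ are*

$$M_{aa}=\cos a\eta-\sin a\eta\tan z\,\sigma^z,\qquad M_{a,a\pm1}=\pm\frac{\sin a\eta}{\cos z}\,\sigma^\pm.\tag{7}$$

*Moreover,*

$$p=\zeta+\zeta^\dagger+2(\theta-1)G+\text{const},\tag{8}$$

*and $\theta\dot\zeta=(\theta-1)\iota$, where*

$$\iota=i[h_{-1},\zeta]-2i\sin\eta\,\partial_z\zeta\tag{9}$$

*and the derivative is taken at fixed $A$.*

*Proof.* In the gauge of $L^\flat$, $A$ is the plain shift. On basis vectors, $A^aL^\flat=L^\flat\sum_bM_{ab}A^b$ reduces to

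$$\cos(z+\alpha)\sin t-\sin\alpha\cos(z+t)=\cos z\sin(t-\alpha),$$

$$\cos(z+\alpha)\cos t+\sin\alpha\sin(z+t)=\cos z\cos(t-\alpha)$$

with $\alpha=a\eta$, and to the same identities with $z\to-z$. Truncation is harmless because the levels $k\ge m$ span an invariant subspace.

Similarly, $\partial_zL^\flat=L^\flat(\zeta-\frac12\tan z)$ at fixed $\bar z$. Restoring the gauge gives $L^\dagger\partial_zL=\zeta+L^\dagger GL-G+\text{const}$. Adding the adjoint yields (8).

Finally, differentiate $\theta\tilde H=\tilde H$ in $z$, in the gauge of $L^\flat$. This shows that $\zeta$ has current $-i\partial_z\tilde h$. By the second expression in (5), applying $\theta$ to this current gives (9). Here we used that $\zeta$ does not depend on $\bar z$ in this gauge. ∎

The zeros of $w_k/|\cos z|$ divide the levels into intervals, which we call *blocks*. Their projections $\Pi$ commute with $L$. There is one block in $S$, and there are $m$ blocks at $\lambda=\pm\infty$. On each edge there are two. On the right edge $u=u_0$ they are

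$$\Pi_1=1_{K<d},\qquad \Pi_2=1_{K\ge d},\qquad dl\equiv-1\pmod m,\quad 0<d<m.$$

Two symmetries follow from (3). In each, the spin flip is combined with a signed permutation of the levels that does not depend on $\lambda$.

**(S1)** Reversing all levels maps $L(z)$ to $\pm L(-\bar z)$.

**(S2)** On an edge, reversing the levels within each block maps $L$ to itself, up to a sign on each block. Thus $\tilde H$, $\omega_z$, $\theta^xp$ and $\theta^xf$ are invariant.

For (S1), substitute $k\to m-k$ in (3). For (S2) on the right edge, substitute $k\to d-k$ or $k\to m+d-k$, and use $d\eta+2u_0\in\pi\mathbb Z$.

## 3. Thermal transfer operator

Let $H_-$ be the Hamiltonian of the sites $x\le0$, and $\varrho_N$ the Gibbs density matrix of the last $N$ of them. For $X,O\in\mathcal A_-$ set

$$\psi_X(O)=\lim_{N\to\infty}\operatorname{tr}\big(\varrho_N^{1/2}X\varrho_N^{1/2}O\big),$$

where the trace includes the auxiliary space. The limit exists for local $X$ by (G1) and (G2), and extends by continuity. The functional $\psi_X$ is positive if $X\ge0$. The map $X\mapsto\psi_X$ is injective, since the half-line KMS state is faithful.

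Let $\mathbb E_k$ be the normalized partial trace that retains the auxiliary space and the last $k$ sites. We work in the Banach space $\mathcal B$ with norm

$$\|X\|_*=\|X\|+\sup_k2^k\|X-\mathbb E_kX\|.$$

For $O\in\mathcal A_+$, the functionals $\omega_z(O\,\cdot)$ and $\omega_z(\cdot\,O)$ on $\mathcal A_-$ have the form

$$\psi_X\quad\text{with}\quad\|X\|_*\le C\|O\|.\tag{10}$$

To see this, put $H'=H-h_0$ and write $e^{-\beta\tilde H}=e^{-\beta H'/2}\,\Xi\Xi^\dagger e^{-\beta H'/2}$. Then trace out the right spins and apply (G1) to $\Xi$. For $O=1$ we obtain an operator $R$ with $c\le R\le C$ and $\|R\|_*\le C$, uniformly on $\bar S$.

Let $E=e^{\beta\tau^{-1}(H_-)/2}e^{-\beta H_-/2}$. For any operator $L$ on the auxiliary space and one spin, define

$$\mathcal T_LX=\Lambda^{-1}\,\tau\operatorname{tr}_0\big(L_0EXE^\dagger L_0^\dagger\big),\qquad \mathcal E(Y)=\operatorname{tr}_0(L_0YL_0^\dagger),$$

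where $Y$ is an auxiliary matrix. The finite-volume formula for $\psi$ gives

$$\psi_{\mathcal T_LX}(O)=\psi_X\big(L_0^\dagger\,\tau^{-1}(O)\,L_0\big).$$

For (3), the right side is $\psi_X(\theta O)$, so $\mathcal T_LR=R$. We write $\mathcal T_1$ for the case of a one-dimensional auxiliary space and $L=1$.

**Lemma 2.** *Suppose that the products $L_1\cdots L_n$ are uniformly bounded, and write $\mathcal T=\mathcal T_L$.*

*(a) We have $\|\mathcal T^nX\|_*\le C(2^{-n}\|X\|_*+\|X\|)$. Thus $\mathcal T$ is power bounded, with essential spectral radius at most $1/2$.*

*(b) Fix $r\ge0$. For each $X\ge0$ and each $n$ there is a matrix $Y\ge0$ such that*

$$c\,\mathcal E^r(Y)-\epsilon_n\le\mathcal T^{n+r}X\le C\mathcal E^r(Y)+\epsilon_n,\qquad\epsilon_n=C2^{-n/2}\|X\|_*.$$

*Proof.* Let $I$ be the last $n$ sites, $I'$ the next $r$ sites, and $I''$ the rest of the half-line. With $U=L_{1-n-r}\cdots L_0$, iteration gives $\mathcal T^{n+r}X=\tau^{n+r}\Phi(\Xi X\Xi^\dagger)$, where

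$$\Xi=e^{\beta(H_I+H_{I''})/2}e^{-\beta H_-/2},\qquad\Phi(Z)=\Lambda^{-n-r}\operatorname{tr}_{I\cup I'}\big(Ue^{-\beta H_I/2}Ze^{-\beta H_I/2}U^\dagger\big).$$

By (G1), $\Xi^{\pm1}$ are bounded and localized near the left end of $I$. The map $\Phi$ is positive, has norm $\|\Phi(1)\|\le C$, and commutes with partial traces in $I''$.

(a) For $r=0$ we get $\|\mathcal T^nX\|\le C\|X\|$ and

$$\|(1-\mathbb E_k)\mathcal T^nX\|\le C\|(1-\mathbb E_{n+k})(\Xi X\Xi^\dagger)\|\le C2^{-k}(2^{-n}\|X\|_*+\|X\|).$$

This is the stated inequality. Applied to $X-\mathbb E_nX$, it shows that $\mathcal T^n$ is within $C2^{-n}$ of the finite-rank operator $\mathcal T^n\mathbb E_n$.

(b) For bounded $n$ take $Y=0$. Otherwise replace $X$ by $X'=\mathbb E_{\lfloor n/2\rfloor}X$, and $\Xi$ by an approximant $\Xi'$ supported on the other sites. The error is at most $\epsilon_n$. Since $X'$ and $\Xi'$ commute, $cX'\le\Xi'X'\Xi'^\dagger\le CX'$. Finally, tracing first over $I$ and then over $I'$ shows that $\Phi(X')=\mathcal E^r(Y)$ for some $Y\ge0$. ∎

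Return to (3). Let $t$ be the product of the nonzero numbers $|w_k|/|\cos z|$. For Hermitian $X$ put $\|X\|_R=\inf\{s:-sR\le X\le sR\}$.

**Lemma 3.** *Let $z\in\bar S$ and $r=2m-2$. If $X$ is Hermitian and $\psi_X(\Pi)=0$ for every block, then*

$$\|\mathcal T_L^{n+r}X\|_R\le(1-ct^2)\|X\|_R+C2^{-n/2}\|X\|_*,\tag{11}$$

*with constants independent of $z$. On the invariant subspace where all $\psi_X(\Pi)$ vanish, $\mathcal T_L$ has spectral radius less than one.*

*Proof.* The Kraus operators of $\mathcal E$ are the four entries of $L$ with respect to the spin. Two of them are diagonal. The $2\times2$ determinant of their values at levels $k\ne k'$ is

$$\pm\frac{\sin(\eta+2i\lambda)\sin((k-k')\eta)}{|\cos z|^2},$$

which is bounded away from zero. By Lagrange interpolation, each $|k\rangle\langle k|$ is a homogeneous polynomial in these two operators, of any prescribed degree at least $m-1$, with bounded coefficients.

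Multiply by powers of the off-diagonal entries. It follows that $t|k\rangle\langle k'|$ is a bounded combination of $r$-fold Kraus products whenever $k,k'$ lie in the same block. Therefore

$$\mathcal E^r(Y)\ge ct^2\sum_\Pi\operatorname{tr}(\Pi Y)\,\Pi\qquad(Y\ge0).$$

Apply Lemma 2(b) to $sR\pm X$ with $s=\|X\|_R$. Its upper bound, and the conservation of $\psi(\Pi)$, give $\operatorname{tr}(\Pi Y)\ge cs-C\epsilon_n$. Its lower bound then gives

$$sR\pm\mathcal T_L^{n+r}X\ge ct^2sR-C\epsilon_n,$$

which is (11).

By Lemma 2(a), the spectrum on the unit circle consists of finitely many semisimple eigenvalues. The corresponding spectral subspace is closed under adjoints, and each of its elements satisfies $\mathcal T_L^{n_i}X\to X$ along a subsequence. If such an $X$ satisfies the hypotheses, (11) forces $X=0$. ∎

For $\mathcal T_1$ these proofs apply with $r=0$ and $t=1$, and the constants depend only on an upper bound for $\beta$. Combining Lemma 2(a) with (11), a fixed power of $\mathcal T_1$ is a strict contraction on $\{\psi_X(1)=0\}$ in the norm

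$$\|X\|_R+\kappa\|X\|_*,\tag{12}$$

for a fixed small $\kappa>0$. Hence the clustering of $\omega$ is uniform in $\eta$ and in bounded $\beta$. By (G1) it passes to open chains. It also passes to correlations in $\omega_z$ between the impurity and distant spins, uniformly on $\bar S$.

For $z\in S$ and operators supported in $[-n,n]$, Lemma 3 and (10) give

$$|\operatorname{cov}_z(O,\theta^xO')|\le C_z\,\rho_z^{|x|-2n}\|O\|\|O'\|,\tag{13}$$

where $\operatorname{cov}_z$ refers to $\omega_z$. Thus $\langle O,O'\rangle_z=\sum_x\operatorname{cov}_z(O,\theta^xO')$ defines a Hilbert space $\mathcal H_z$ with a unitary time evolution.

For a left spin operator $a$ we have $\omega_z(a)=\omega_z(\tau^{-x}a)\to\omega(a)$ as $x\to\infty$. Placing operators to the left of the impurity therefore embeds $\mathcal H$ isometrically in $\mathcal H_z$. The embedding intertwines the time evolutions, because by the Lieb–Robinson bound the two evolutions of $\tau^{-x}a$ differ exponentially little.

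In particular, $\langle Q,\dot O\rangle_z=0$ for every conserved $Q\in\mathcal H$ and every local $O$. The vectors $p$ and $\zeta$ are conserved, by their continuity equations.

## 4. Quasilocality at finite temperature

The constants in (13) deteriorate at the boundary of $\bar S$. Operators linear in $A$ behave better. Put $\varepsilon=u_0-|u|$.

**Lemma 4.** *There are $C$ and $\rho<1$, independent of $z\in S$, such that*

$$|\operatorname{cov}_z(O,\theta^x(aA))|\le C\varepsilon^{-1/2}\rho^x\|O\|\|a\|$$

*for $O\in\mathcal A_+$, left spin operators $a$, and $x\ge0$. If $a$ acts on the sites $-1,0$, then $aA$ has norm at most $C\varepsilon^{-1/2}\|a\|$ in $\mathcal H_z$.*

*Proof.* At each edge exactly one weight of $A$ diverges, like $\varepsilon^{-1/2}$. Hence the matrices $B_b=\varepsilon^{1/2}A^b$, $0<b<m$, extend continuously to $\bar S$ and never vanish.

For $X\in\mathcal B$ put $X_b=\operatorname{tr}_{\rm aux}(A^bX)$. By Lemma 1, $\mathcal T_L$ induces the evolution

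$$X_b\mapsto\sum_{b'}\mathcal T_1[M_{bb'}]X_{b'},\qquad \mathcal T_1[s]X:=\Lambda^{-1}\tau\operatorname{tr}_0(s_0EXE^\dagger).\tag{14}$$

This operator is continuous on $\bar S$ and block triangular. The component $X_0$ evolves by $\mathcal T_1$, which has spectral radius less than one on $\{\psi_{X_0}(1)=0\}$.

The block with $b,b'\ge1$ also has spectral radius less than one, at every point of $\bar S$. Indeed, arbitrary data $X_b$ are represented by

$$X=\sum_{b\ge1}\frac{B_b^\dagger\otimes X_b}{\operatorname{tr}B_b^\dagger B_b},$$

and their evolution is $\operatorname{tr}_{\rm aux}(B_b\mathcal T_L^nX)$. This $X$ has no diagonal part, so Lemma 3 applies.

By compactness of $\bar S$, the powers of (14) decay uniformly. Now use (10) and $\|A^b\|\le C\varepsilon^{-1/2}$. The last assertion follows by summing over $x$. ∎

Let $U_n=M_1\cdots M_n$, where $M_x$ is the $m\times m$ matrix (7) at site $x$. On indices $a\ge1$, conjugation by $\operatorname{diag}(\sin a\eta)$ identifies $M$ with the spin flip of the matrix $\mathbf L_0$ of [5]. The densities $q_r$ of [5] are therefore given by

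$$Pq_r(\varphi)P=\sigma^+\otimes(U_{r-2})_{11}\otimes\sigma^-,\qquad\varphi=\tfrac\pi2+z.\tag{15}$$

**Theorem 1.** *At every finite temperature, and locally uniformly in $z\in S$, each entry $e=(U_n)_{ab}$ with $a,b\ge1$ satisfies*

$$\|e\|\le C,\qquad\omega(e^\dagger e+ee^\dagger)\le C\rho^n.$$

*The series $y(\varphi)=\sum_{r\ge2}q_r(\varphi)$ is a holomorphic family of conserved vectors in $\mathcal H$. The vectors $\zeta$ and $\iota$ belong to $\mathcal H$, are holomorphic in $z$, and*

$$\zeta=\tfrac12\tan z\,\sigma^z+\frac{\sin\eta}{\cos^2z}\,Py(\tfrac\pi2+z)P.\tag{16}$$

*Proof.* (i) Up to translation, $\theta^n(A^a)=\sum_b(U_n)_{ab}A^b$. The powers of $A$ are linearly independent and $\theta$ preserves norms. Hence all entries of $U_n$ are bounded, and Lemma 2 applies to $\mathcal T_M$.

(ii) Let $\Pi'=1-|0\rangle\langle0|$ and $z\ne0$. We claim that $\mathcal T_M$ has spectral radius less than one on the invariant subspace $\{X=\Pi'X\Pi'\}$. The interpolation argument of Lemma 3 shows that products of $r=2m-2$ Kraus operators span every $|a\rangle\langle b|$ with $a\ge1$. Thus $\mathcal E^r(Y)\ge c\operatorname{tr}(Y)\Pi'$ for $Y\ge0$. By Lemma 2(b), every nonzero positive fixed point of $\mathcal T_M$ dominates a positive multiple of $\Pi'$.

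Suppose the subspace contains an eigenvector $X$ with unimodular eigenvalue. Then $\operatorname{Re}(e^{i\alpha}X)\le\|X\|\,\mathcal T_M^n\Pi'$ for all $\alpha$ and $n$. Hence the Cesàro limit $X'$ of $\mathcal T_M^n\Pi'$ is nonzero. The Cesàro limit $X''$ of $\mathcal T_M^n1$ has a nonzero $00$ entry, since that entry evolves by $\mathcal T_1$.

Let $s$ be maximal with $X''-sX'\ge0$. This difference is a nonzero positive fixed point, so it dominates a positive multiple of $X'$. That contradicts maximality and proves the claim.

(iii) If $R_1$ represents $\omega$ on the left spins, then

$$\sum_{a,b\ge1}\omega\big((U_n)_{ab}^\dagger(U_n)_{ab}\big)=\psi_{\mathcal T_M^n(\Pi'R_1)}(\Pi').$$

This decays exponentially, locally uniformly for $z\ne0$. The left side is subharmonic, so the estimate extends to $z=0$. The same argument with entries $M_{ab}^\dagger$ bounds $\omega(ee^\dagger)$.

(iv) Consider a bounded operator $O$ supported within distance $n$ of the impurity, with $\omega_z(O^\dagger O+OO^\dagger)\le C\rho^n$. Its norm in $\mathcal H_z$ is exponentially small: use Cauchy–Schwarz for $|x|\le3n$ and (13) otherwise. The same holds in $\mathcal H$, by clustering.

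For a local left spin operator $a$, the terms of $\theta^n(aA)$ that still contain $A$ therefore tend to zero in $\mathcal H_z$. The remaining terms give

$$aA=-\frac{\sin\eta}{\cos z}\sum_{n\ge0}a\otimes(U_n)_{11}\otimes\sigma^-,$$

and the series converges locally uniformly in $\mathcal H$. All remaining assertions follow. ∎

## 5. The edge of the strip

For $z=u_0+i\lambda$ and $i=1,2$, define

$$g_i(\lambda,\beta)=\lim_{n\to\infty}\frac{\operatorname{tr}\big(\Pi_i\,e^{-\beta(H_{[1,n]}+2\sin\eta\,p_n)}\big)}{\operatorname{tr}e^{-\beta H_{[1,n]}}},\qquad\vartheta=\frac{g_2}{g_1+g_2}.\tag{17}$$

The limits exist and are positive by (G1) and (G2). Moving the impurity to the middle of the chain shows that $\vartheta=\omega_z(\Pi_2)$. Let $\omega_i=\omega_z(\Pi_i\,\cdot)/\omega_z(\Pi_i)$, and write

$$[O]=\omega_1(O)-\omega_2(O).$$

**Lemma 5.** *On the right edge,*

$$\partial_\beta\vartheta=2\sin\eta\,\vartheta(1-\vartheta)[p],\qquad\partial_\lambda\vartheta=-\beta\,\vartheta(1-\vartheta)[f].\tag{18}$$

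*The functions $\langle\sigma^z,p\rangle_z$ and $\langle\sigma^z,f\rangle_z=4\langle j,p\rangle_z$ are bounded in $S$. They extend continuously to the right edge, with values $m\vartheta(1-\vartheta)[p]$ and $m\vartheta(1-\vartheta)[f]$.*

*Proof.* Place the impurity in the middle of a finite chain. Differentiation in $\lambda$ gives, in the limit, $\partial_\lambda\log g_i=\beta\omega_i(f)$.

Next, $-\partial_\beta\log g_i$ is the sum over bonds of the change in mean energy caused by the impurity. By clustering, the terms decay exponentially, uniformly in the volume and in bounded $\beta$. In the limit, $\theta$-invariance gives $\omega_i(h_x)=\omega(h_x)$ for $x\ne0$. Also $\theta\tilde h=h_{-1}+2\sin\eta\,p$. Hence $-\partial_\beta\log g_i=2\sin\eta\,\omega_i(p)$, which proves (18).

For $z\in S$, stationarity gives

$$\operatorname{cov}_z(\dot\sigma^z_{-1},\theta^xp)+\operatorname{cov}_z(\sigma^z_{-1},\theta^x\dot p)=0.$$

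Insert the two continuity equations, multiply by $x$ and sum. This yields $4\langle j,p\rangle_z=\langle\sigma^z,f\rangle_z$.

Conservation of $\sigma^z-2K$ gives $\theta^{-1}\sigma_0^z=\sigma_1^z+2(\theta^{-1}-1)K$. Telescoping, and using (13), we find

$$\langle\sigma^z,O\rangle_z=\sum_{x\in\mathbb Z}\operatorname{cov}_z(\sigma_x^z,O)-2\operatorname{cov}_z(K,O).$$

For $O=p,f$ the right side is bounded and continuous on $\bar S$, by uniform clustering. On the edge, (S2) makes the sum over $x$ vanish. It also allows $K$ to be replaced by the midpoint of its block. The midpoints differ by $m/2$, which gives the stated values. ∎

The next lemma is the key step. It says that, as seen by odd observables, the charge $p$ has a sharp velocity at the edge.

**Lemma 6.** *We have $[p]>0$. The function $v(\lambda)=[f]/[p]$ satisfies $|v|\le v_{\max}$, an absolute constant. As $z\in S$ tends to $u_0+i\lambda$, there are numbers $v_z\to v(\lambda)$ such that*

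$$\langle Q,f-v_zp\rangle_z\to0\qquad\text{for every odd }Q\in\mathcal H.\tag{19}$$

*Proof.* (i) *The slow mode.* Put $\delta=\sqrt{u_0-u}$. Then $L$, and hence $\mathcal T_L$, is real analytic in $(\delta,\lambda)$ near $\delta=0$.

Restrict $\mathcal T_L$ to $\{\psi_X(1)=0\}$. At $\delta=0$, Lemma 3 shows that $1$ is a simple eigenvalue and that the rest of the spectrum lies in a smaller disc. Analytic perturbation theory [20] gives a simple real eigenvalue $1-\gamma$ near $1$. Together with (10), it gives, for fixed local Hermitian $O,O'$,

$$\operatorname{cov}_z(O,\theta^xO')=a(O)\,b(O')\,(1-\gamma)^x+O(\rho^x),\qquad x\ge0.\tag{20}$$

Here $\rho<1$ and the error bound are uniform near the edge point. The functionals $a,b$ are Hermitian and analytic in $(\delta,\lambda)$, and $b(\theta O)=(1-\gamma)b(O)$. At $\delta=0$ we can normalize them so that

$$b(O)=[O],\qquad a(O)=\vartheta(1-\vartheta)[O].$$

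Take $O=\Pi_1$ in (20) and compare decay rates. Uniform clustering shows that $b$ vanishes on left spin operators. Lemma 4 then shows that $b(\zeta)=b(\zeta^\dagger)=0$.

(ii) *Positivity of $[p]$.* Since $G=-\frac12\sum_{k=1}^{K}\cot(k\eta+2u)$, we have $G=\Pi_2/(4\delta^2)+O(1)$. Applying $b$ to (8) gives $b(p)=-2\gamma\,b(G)$, and therefore

$$\gamma=2\delta^2\big([p]+O(\delta)\big).$$

On the other hand, $t\ge c\delta$ near the edge point. Applying (11) to the slow eigenvector gives

$$(1-\gamma)^{n+r}\le1-c\delta^2+C2^{-n/2}.$$

Choosing $n$ of order $\log(1/\delta)$ yields $\gamma\ge c\delta^2/\log(1/\delta)$. Hence $[p]>0$.

(iii) *Removal of the slow mode.* Set $v_z=b(f)/b(p)$ and $O_z=f-v_zp$, so that $b(O_z)=0$. By (20), $O_z$ stays bounded in $\mathcal H_z$.

Let $Q$ first be a local odd Hermitian operator on the left. Since also $b(Q)=0$, we have $|\operatorname{cov}_z(Q,\theta^xO_z)|\le C\rho^{|x|}$ uniformly. Each of these terms tends to zero at the edge by (S2). This proves (19) for local $Q$. Boundedness of $O_z$ extends it to all odd $Q\in\mathcal H$.

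(iv) *The velocity bound.* Fix $z\in S$ and put $c_x(T)=\operatorname{cov}_z(p(T),\theta^xp)$. By (6),

$$\sum_xx\,c_x(T)=T\langle f,p\rangle_z+\text{const}.$$

By Cauchy–Schwarz at a fixed wave number $\alpha$,

$$\Big|\sum_xe^{i\alpha x}c_x(T)\Big|\le\sum_x|c_x(0)|.$$

The bonds of $\tilde H$ have norms bounded by an absolute constant. The Lieb–Robinson bound and (13) thus give an absolute $v_{\max}$ for which $\sum_{|x|>v_{\max}T}|x\,c_x(T)|\to0$. Bernstein's inequality for trigonometric polynomials now yields

$$|\langle f,p\rangle_z|\le v_{\max}\sum_x|c_x(0)|.$$

Multiply by $\gamma$ and approach the edge. By (20), this becomes $|[f]|\,[p]\le v_{\max}[p]^2$. ∎

## 6. Proof of saturation

Define the odd charges $y^-(\varphi)=\frac12\big(y(\varphi)-Py(\varphi)P\big)$, and put

$$\chi=\frac{m^2}{\pi}\,\vartheta(1-\vartheta)[p],\qquad N=\int_0^\beta\chi\,d\beta'.$$

At $\beta=0$, $\vartheta$ does not depend on $\lambda$. Thus (18) gives

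$$\chi=\frac{m^2}{2\pi\sin\eta}\,\partial_\beta\vartheta>0,\qquad v\chi=-\frac{2\sin\eta}{\beta}\,\partial_\lambda N.\tag{21}$$

**Theorem 2.** *Let $\eta=\pi l/m$ with coprime $0<l<m$, and let $0<\beta<\infty$. The time-averaged current $\bar j$ lies in the closed span of $\sigma^z$ and the charges $y^-(\varphi)$, $|\operatorname{Re}\varphi-\frac\pi2|<\frac\pi{2m}$. Moreover,*

$$D=\frac1{32}\int_{\mathbb R}v^2\chi\,d\lambda=\frac{\sin^2\eta}{8\beta^2}\int_{\mathbb R}\frac{(\partial_\lambda N)^2}{\partial_\beta N}\,d\lambda.\tag{22}$$

*Equivalently, (1) holds with $g_1,g_2$ given by (17).*

*Proof.* Let $Q\in\mathcal H$ be real, odd and conserved, and put $w(z)=\langle Q,f\rangle_z$.

(i) *The function $w$ is harmonic.* Differentiate (8) in time and compare with (6) and (9). The local operator $f-\theta^{-1}(\iota+\iota^\dagger)-2\dot G$ is then $\theta$-invariant, so it is null in $\mathcal H_z$ by (13). Since $\langle Q,\dot G\rangle_z=0$,

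$$w(z)=2\operatorname{Re}\langle Q,\iota(z)\rangle.$$

This is harmonic by Theorem 1. By (S1) it is odd in $u$.

(ii) *A sum rule.* Formula (9) and Lemma 4 give

$$\langle Q,\iota(z)\rangle=2\tan z\,\langle Q,j\rangle+O(\varepsilon^{-1/2}e^{-|\lambda|}).$$

In particular, $|w|\le C\varepsilon^{-1/2}e^{-|\lambda|}$, and $\langle Q,\iota\rangle\to\pm2i\langle Q,j\rangle$ as $\lambda\to\pm\infty$. Apply Cauchy's theorem to a long rectangle between the lines $\operatorname{Re}z=0$ and $\operatorname{Re}z=u$. It gives

$$\int_{\mathbb R}w(u+i\lambda)\,d\lambda=8u\,\langle Q,j\rangle,\qquad0\le u<u_0.\tag{23}$$

Suppose that $w$ extends continuously to the right edge, with nonnegative values. We claim that (23) then holds at $u=u_0$ too. Choose a smooth compactly supported cutoff $0\le\phi\le1$, equal to one near zero and nonincreasing in $|\lambda|$. Put

$$I_s(u)=\int w(u+i\lambda)\,\phi(\lambda/s)\,d\lambda.$$

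Then $I_s(0)=0$, and harmonicity gives $|I_s''(u)|\le Cs^{-2}(u_0-u)^{-1/2}$. Hence $I_s(u)=(u/u_0)I_s(u_0)+O(s^{-2})$. Let $s\to\infty$ at a fixed $0<u<u_0$. Monotone convergence on the edge gives

$$\int_{\mathbb R}w(u_0+i\lambda)\,d\lambda=\frac{4\pi}{m}\langle Q,j\rangle.\tag{24}$$

(iii) *The Drude weight.* Take $Q=\bar j$. Since $p$ is conserved, $\langle Q,p\rangle_z=\langle j,p\rangle_z$. By Lemmas 5 and 6, $w$ extends continuously to the right edge, with value

$$v\cdot\frac m4\,\vartheta(1-\vartheta)[f]=\frac{\pi}{4m}\,v^2\chi\ge0.$$

Now (24) and $\langle\bar j,j\rangle=2D$ give the first equality in (22). The second equality, and (1), follow from (21).

(iv) *Saturation.* The span in the theorem consists of odd conserved vectors. It is closed under adjoints, since $q_r(\varphi)^\dagger=Pq_r(\pi-\bar\varphi)P$. Let $Q$ be the component of $\bar j$ orthogonal to it. Then $Q$ is real, odd and conserved.

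By (16) and (8), $\langle Q,p\rangle_z=0$ throughout $S$. Lemma 6 shows that $w$ vanishes on the edge. Therefore (24) gives $\langle Q,Q\rangle=\langle Q,j\rangle=0$. ∎

Two checks fix the normalization. For $m=2$, (17) gives the Fermi function $\vartheta=(1+e^{-4\beta/\cosh2\lambda})^{-1}$, and (1) is the free-fermion Drude weight. For general $m$, (4) gives, to leading order as $\beta\to0$,

$$\chi=\frac m\pi\,\frac{\sin(\pi/m)}{\cosh2\lambda+\cos(\pi/m)},\qquad v=\frac{4\sin\eta\,\sinh2\lambda}{\cosh2\lambda+\cos(\pi/m)}.$$

Inserting these in (22) reproduces the high-temperature expression of [4,5],

$$\frac{\sin^2\eta}{4\sin^2(\pi/m)}\Big(1-\frac m{2\pi}\sin\frac{2\pi}m\Big).$$

Formula (1) has the form of Zotos' result as written in [9], with $\vartheta$ in place of the filling fraction of the last string. We neither use nor prove that $\vartheta$ solves the TBA equations.

## 7. Periodic boundary conditions

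In [5] the time average is taken before the thermodynamic limit. Let $\omega_n$ be the Gibbs state of a ring of $n$ sites, and $\bar J_n$ the infinite-time average of its total current $J_n$.

**Theorem 3.** *Under the hypotheses of Theorem 2, $\ \omega_n(\bar J_n^2)/(2n)\to D$.*

*Proof.* By (G1) and (G2), $\omega_n\le C\omega$ on $n$ consecutive sites, and $\omega_n\to\omega$ locally.

The states $\omega_n$ also cluster exponentially, uniformly in $n$. Given two arcs a distance $s$ apart, cut the ring in the middle of one gap. Then $\omega_n$ is the open-chain state weighted by an operator localized near its two ends. Truncate this operator at distance $\kappa s$, expand it in $O(4^{2\kappa s})$ Pauli products, and use the clustering of the open chain. For small $\kappa$ the total error is exponentially small in $s$.

By Lemma 1 of [5], the exactly conserved operator $Y_n(\varphi)$ is the sum of the translates of $q_2,\dots,q_n$ and of a remainder. The remainder is a fixed linear combination of one-site operators tensored with spin-flipped entries $(U_{n-1})_{ab}$, $a,b\ge1$. By Theorem 1 and clustering, the translates of a term of length $r$ have a sum of variance at most $Cn\rho^r$. Hence the covariances per site of $Y_n(\varphi)$, its spin flip, the magnetization and $J_n$ converge to the corresponding inner products in $\mathcal H$.

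Let $Q$ be any finite combination of $\sigma^z$ and the $y^-(\varphi)$. The Mazur–Suzuki inequality [21] now gives

$$\liminf_n\frac{\omega_n(\bar J_n^2)}n\ge2\operatorname{Re}\langle j,Q\rangle-\langle Q,Q\rangle.$$

By Theorem 2 the supremum of the right side is $2D$.

Conversely, $\omega_n(\bar J_n^2)$ is at most the variance of the average of $J_n$ over any finite time $T$. Per site, that variance tends to $\langle j_T,j_T\rangle$, by clustering and the Lieb–Robinson bound. Now use (2). ∎

## 8. Application: ballistic transport throughout the easy-plane regime

We now allow any $\eta\in(0,\pi)$. The densities $q_r$ are defined by (7) and (15), with $a$ ranging over all positive integers. For commensurate $\eta$ this agrees with the previous definition, since $\sin m\eta=0$.

**Lemma 7.** *For every $\beta_0$ there are $u_1>0$, $C$ and $\rho<1$ such that*

$$|\langle\sigma^z,q_r(\tfrac\pi2+z)\rangle|\le C\rho^r$$

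*for all $\eta\in(0,\pi)$, $0\le\beta\le\beta_0$ and $|\operatorname{Re}z|\le u_1$.*

*Proof.* We work without an auxiliary space. Let $\mathsf R_\alpha$ be the global rotation $\sigma^\pm\mapsto e^{\pm i\alpha}\sigma^\pm$. Let $X_a$ now denote the Fourier component of $X$ with $\mathsf R_\alpha X_a=e^{-ia\alpha}X_a$. Define

$$\nu=i\tan z\,\sigma^z+\frac{\sigma^y}{\cos z},\qquad P_\pm=\frac{1\pm\nu}2,\qquad\mathcal R=\sum_\pm\mathsf R_{\mp\eta}\,\mathcal T_1[P_\pm].$$

Since $\sum_bM_{ab}=e^{ia\eta}P_++e^{-ia\eta}P_-$, the operator $\mathcal R$ acts on Fourier components exactly as in (14). It preserves $\psi_X(1)$ and the subspace $\{X_0=0\}$.

For $u=0$ the $P_\pm$ are orthogonal projections. Iterating gives $\mathcal R^nX=\tau^n\Phi(\Xi X\Xi^\dagger)$, with $\Xi$ as in Lemma 2 for $r=0$ and

$$\Phi(Z)=\Lambda^{-n}\sum_{s\in\{\pm1\}^n}\mathsf R_{-\eta\sum s_x}\operatorname{tr}_I\big(P_s\,e^{-\beta H_I/2}Ze^{-\beta H_I/2}\big).$$

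Each $P_s$ is a product of rotated projections $P_{s_x}$, with angles determined by the preceding signs. They form a basis of spin-helix type (compare [22]), and $\sum_sP_s=1$.

Thus $\Phi$ is positive, commutes with partial traces outside $I$, and maps operators on $I$ to scalars. Also $c\le\Phi(1)\le C$. These are the only properties of $\Phi$ used in Lemmas 2 and 3 when $r=0$ and $t=1$. A fixed point $R$ with uniform bounds is given by the Cesàro limit of $\mathcal R^n1$.

As in (12), a fixed power of $\mathcal R$ is therefore a strict contraction on $\{X_0=0\}$, uniformly in $\eta$, $\lambda$ and $\beta\le\beta_0$. Since $\|\nu(z)-\nu(i\lambda)\|\le C|u|$, this persists for $|u|\le u_1$.

By (10) and (15), $\operatorname{cov}(\sigma_x^z,Pq_rP)$ is obtained by applying $r-2$ steps of $\mathcal R$ to an operator of charge $a=1$ and bounded norm. If $x$ lies inside the support, one step has $P_\pm$ replaced by $\frac12\{\sigma^z,P_\pm\}$. That step is bounded and also preserves $\{X_0=0\}$. The covariance is thus at most $C\rho^r$, uniformly in $x$.

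For $x$ farther than a large multiple of $r$ from the support, use clustering and the trivial bound $\|q_r\|\le C^r$. Summing over $x$ and enlarging $\rho$ proves the lemma. ∎

Consequently the function

$$F(z)=\tfrac12\langle\sigma^z,\sigma^z\rangle\tan z+\frac{\sin\eta}{\cos^2z}\sum_{r\ge2}\langle\sigma^z,Pq_r(\tfrac\pi2+z)P\rangle$$

is holomorphic in a strip whose width does not depend on $\eta$. It is jointly continuous in $(z,\eta,\beta)$, by uniqueness of the KMS state and uniform clustering. In a smaller strip, $F'$ and $F''$ are $O(e^{-2|\lambda|})$, uniformly in $\eta$ and bounded $\beta$. Define

$$\chi_*(\lambda)=\operatorname{Re}F'(i\lambda),\qquad N_*=\int_0^\beta\chi_*\,d\beta',\qquad D_*=\frac{\sin^2\eta}{8\beta^2}\int_{\mathbb R}\frac{(\partial_\lambda N_*)^2}{\chi_*}\,d\lambda,$$

with $0/0$ read as $0$.

**Theorem 4.** *Fix $0<\beta<\infty$. The function $D_*(\eta)$ is continuous and strictly positive on $(0,\pi)$, and the following hold.*

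1. *If commensurate anisotropies with denominators tending to infinity converge to $\eta$, their values of $D$ converge to $D_*(\eta)$.*
2. *We have $D(\eta)\ge D_*(\eta)>0$ for every $\eta$. Spin transport is therefore ballistic for all $-1<\Delta<1$.*
3. *At every commensurate $\eta$ we have $D(\eta)>D_*(\eta)$, so $D$ is discontinuous there.*
4. *We have $D=D_*$ on a dense $G_\delta$ subset of $(0,\pi)$.*

*Proof.* (i) For commensurate $\eta$, (8) and (16) give $2\operatorname{Re}F=\langle\sigma^z,p\rangle_z$ in $S$. This function is odd in $u$ by (S1). By Lemma 5 its boundary value is $2u_0\chi$. For large $m$, therefore,

$$\chi(\lambda)=\frac1{u_0}\int_0^{u_0}\operatorname{Re}F'(u+i\lambda)\,du.$$

Along the sequences in assertion 1, it follows that $\chi\to\chi_*$ and $\partial_\lambda N\to\partial_\lambda N_*$, with a common bound $Ce^{-2|\lambda|}$. The inequality

$$\frac{2\sin\eta}{\beta}\,|\partial_\lambda N|\le v_{\max}\,\chi$$

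from Lemma 6 passes to the limit. Dominated convergence in (22) proves assertion 1. It also proves the continuity of $D_*$.

(ii) From the limits of $F$ at $\pm i\infty$ we obtain $\int\chi_*\,d\lambda=\langle\sigma^z,\sigma^z\rangle$. This is nonnegative, continuous in $\beta$, and equal to one at $\beta=0$. Hence

$$0<\int N_*\,d\lambda<\infty.$$

So $N_*$ is not constant, and $D_*>0$.

(iii) For fixed $T$, $\langle j_T,j_T\rangle$ is continuous in $\eta$, by the Lieb–Robinson bound and uniform clustering. By (2), $D$ is upper semicontinuous. Assertion 2 now follows from assertion 1. Each set $\{D-D_*<1/k\}$ is open by semicontinuity and dense by assertion 1. Baire's theorem gives assertion 4.

(iv) Let $\eta$ be commensurate. The bounded harmonic function $\operatorname{Re}F$ has boundary values $\pm u_0\chi$. The Poisson formula for the strip gives

$$\chi_*=\mathcal K*\chi,\qquad\mathcal K(\lambda)=\frac{m}{2\cosh^2m\lambda},\qquad\int\mathcal K\,d\lambda=1.$$

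Integrating in $\beta$ gives $N_*=\mathcal K*N$. By (21) and Cauchy–Schwarz,

$$32D_*=\int\frac{(\mathcal K*(v\chi))^2}{\mathcal K*\chi}\,d\lambda\le\int v^2\chi\,d\lambda=32D.$$

Equality requires $v$ to be constant. By (21), $N$ would then be monotone in $\lambda$, which is incompatible with $0<\int N\,d\lambda<\infty$. This proves assertion 3. ∎

## 9. Conclusions

At every finite temperature and commensurate easy-plane anisotropy, the conserved part of the spin current is exhausted by the known quasilocal charges and the magnetization. Its norm is given by the static formula (1). Ballistic transport throughout the easy-plane regime, and the discontinuities of the Drude weight, follow from that formula.

Three problems remain.

1. Show that $D=D_*$ at every incommensurate anisotropy. This seems to require control of the edge analysis uniformly in $m$.
2. Prove that $g_1/g_2$ solves the last TBA equation, which would connect (1) with the known low-temperature expansions.
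3. Treat a nonzero magnetic field, where (S2) no longer separates the current from the even charges.

## References

1. X. Zotos, Phys. Rev. Lett. 82 (1999) 1764.
2. J. Benz, T. Fukui, A. Klümper, C. Scheeren, J. Phys. Soc. Jpn. Suppl. 74 (2005) 181.
3. T. Prosen, Phys. Rev. Lett. 106 (2011) 217206.
4. T. Prosen, E. Ilievski, Phys. Rev. Lett. 111 (2013) 057203.
5. T. Prosen, Nucl. Phys. B 886 (2014) 1177; arXiv:1406.2258.
6. R. G. Pereira, V. Pasquier, J. Sirker, I. Affleck, J. Stat. Mech. (2014) P09037.
7. A. De Luca, M. Collura, J. De Nardis, Phys. Rev. B 96 (2017) 020403.
8. E. Ilievski, J. De Nardis, Phys. Rev. Lett. 119 (2017) 020602.
9. A. Urichuk, Y. Oez, A. Klümper, J. Sirker, SciPost Phys. 6 (2019) 005.
10. A. Klümper, K. Sakai, arXiv:1904.11253.
11. B. Bertini, F. Heidrich-Meisner, C. Karrasch, T. Prosen, R. Steinigeweg, M. Žnidarič, Rev. Mod. Phys. 93 (2021) 025003.
12. A. Berkovich, C. Gómez, G. Sierra, Nucl. Phys. B 415 (1994) 681.
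13. Y. Miao, J. Lamers, V. Pasquier, SciPost Phys. 11 (2021) 067.
14. N. Andrei, H. Johannesson, Phys. Lett. A 100 (1984) 108.
15. B. Pozsgay, Phys. Rev. Lett. 125 (2020) 070602.
16. H. Araki, Commun. Math. Phys. 14 (1969) 120.
17. B. Doyon, Commun. Math. Phys. 391 (2022) 293.
18. D. Pérez-García, A. Pérez-Hernández, Commun. Math. Phys. 399 (2023) 929.
19. O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer, 1997.
20. T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.
21. P. Mazur, Physica 43 (1969) 533; M. Suzuki, Physica 51 (1971) 277.
22. V. Popkov, X. Zhang, F. Göhmann, A. Klümper, arXiv:2303.14056.
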